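\documentclass[10pt]{amsart}
\usepackage{amssymb,latexsym}

\newtheorem{theorem}{Theorem}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}

\begin{document}
\title[NLS in dimensions four and five]{On decay and modified scattering for the nonlinear Schr\"odinger equation in dimensions four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that small solutions of $i\partial_tu+\Delta u=\lambda|u|^{p-1}u$ in dimensions $n=4,5$, with data in $H^s(\R^n)\cap L^2(|x|^{2s}dx)$, $s>n/2$, decay like $|t|^{-n/2}$ for every $p\ge 1+2/n$ and either sign of $\lambda$. They exhibit modified scattering if $p=1+2/n$ and they scatter if $p>1+2/n$. For the critical power and general small data this was known only for $n\le3$. The proof rests on a persistence estimate for a localized fractional weighted norm, which we compute from increments in space and in time.
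\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the large time behavior of small solutions of the initial value problem (IVP)
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u=\lambda|u|^{p-1}u,\qquad t\in\R,\ x\in\R^n,\ \lambda\in\R,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
with data in the fractional weighted Sobolev spaces
$$
Z_{s,r}=H^s(\R^n)\cap L^2(|x|^{2r}dx).
$$
By a global solution we mean a function $u\in C(\R:L^2(\R^n))\cap L^\infty(\R^{n+1})$ satisfying the Duhamel formula. By Gronwall's inequality there is at most one.

Free solutions with localized data decay like $|t|^{-n/2}$. At this rate the potential $|u|^{p-1}$ is integrable in time exactly when $p>1+2/n$. For $p=1+2/n$ one expects a logarithmic correction of the phase, as found by Ozawa \cite{Oz} and Ginibre and Ozawa \cite{GO} for the final state problem. For the IVP the basic result is due to Hayashi and Naumkin.

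\begin{TA}$($\cite{HN}$)$
Let $n\le3$, $p=1+2/n$ and $n/2<s<p$. If $u_0$ is small in $Z_{s,s}$, then the IVP \eqref{NLS} has a global solution with $\|u(t)\|_\infty\le C(1+|t|)^{-n/2}$. It behaves asymptotically like a free solution with a logarithmic phase correction.
\end{TA}

Our aim is to go beyond dimension three. To explain the difficulty we use the pseudo-conformal transformation, as in \cite{CW}. For $t\ge0$ write
\begin{equation}\label{pc}
u(t,x)=(1+t)^{-n/2}\,e^{\frac{i|x|^2}{4(1+t)}}\;\overline{v(\tau,y)},\qquad \tau=\frac1{1+t},\quad y=\frac{x}{1+t}.
\end{equation}
Then \eqref{NLS} becomes
\begin{equation}\label{lens}
i\partial_\tau v+\Delta v=\tau^{\nu-1}V(v)\,v,\qquad 0<\tau\le1,
\end{equation}
with $V(z)=\lambda|z|^{p-1}$, $\nu=n(p-1)/2-1$ and $v(1)=e^{i|y|^2/4}\,\overline{u_0}$. Decay of $u$ at the free rate means that $v$ is bounded. Fractional weights become fractional derivatives:
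$$
\||x|^se^{-i(1+t)\Delta}u(t)\|_2=2^s\|D^sv(\tau)\|_2,\qquad D^s=(-\Delta)^{s/2}.
$$
Theorem A is proved by showing that such a norm grows at most like a small power of $t$. One needs $s>n/2$ to control $v$ in $L^\infty$, and $s\le p$ to differentiate the nonlinearity. These conditions are incompatible for $n\ge4$. The second one can be relaxed to $s<p+1/2$, see \cite{PT}, but not further, since $|y_1|^{p-1}y_1\notin H^{p+1/2}_{loc}$. This is still not enough, because $p+1/2\le n/2$ when $p=1+2/n$ and $n\ge4$.

We therefore propagate a weaker norm, which measures each frequency only on the region that it can cross before $\tau=0$. Let $P_N$, $N=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley operators, and let
$$
\|f\|_{[R]}=\sup_Q\|f\|_{L^2(Q)},\qquad \rho_N(\tau)=N^{-1}+N\tau,
$$
where $Q$ runs over the cubes of side $R$ parallel to the axes. With $\mu=s-9/5$ we define
\begin{equation}\label{norm}
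\|f\|_{X_\tau}=\sup_{N}\ \sup_{R>0}\ N^s\min\Big\{1,\frac{\rho_N(\tau)}R\Big\}^{\mu}\,\|P_Nf\|_{[R]}.
\end{equation}
This norm increases with $\tau$ and is bounded by $C\|f\|_{H^s}$. It still controls the H\"older norm of order $s-n/2$, uniformly in $\tau$. Our main estimate is the following.

\begin{theorem}\label{T1}
Let $n\in\{4,5\}$, $\alpha=2/n$, $n/2<s\le n/2+1/10$ and $\nu\ge0$. Let $V\in C^\infty(\C)$ be real, depend only on $|z|$, and satisfy
\begin{equation}\label{V}
|\nabla^kV(z)|\le C_*|z|^{\alpha-k},\qquad 0<|z|\le1,\quad 0\le k\le3.
\end{equation}
There are $m_0\in(0,1/10]$ and $C$, depending only on $n,s,\nu,C_*$, with the following property. If $0<\tau_0<1$, if $v\in C^1([\tau_0,1]:H^\infty(\R^n))$ solves \eqref{lens}, and if $|v|\le m\le m_0$, then
\begin{equation}\label{main}
\|v(\tau)\|_{X_\tau}\le C\,\tau^{-Cm^\alpha}\|v(1)\|_{H^s},\qquad \tau_0\le\tau\le1.
\end{equation}
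\end{theorem}

\underline{Remarks}: (a) Our treatment of the initial data follows Fonseca, Linares and Ponce \cite{FLP}; see also Nahas and Ponce \cite{NP}. A fractional weight is a fractional derivative on the transform side. Such a derivative can be computed from increments, as in Stein's characterization \cite{St}, and an increment passes through a unimodular factor leaving an explicit point-wise remainder. We use this for the quadratic phase in \eqref{pc}, see \eqref{pointwise}. Similar identities appear in the time variable, for the phase of the group in \eqref{parts} and for the nonlinear phase in \eqref{leibniz}.

(b) Trading one time derivative for two space derivatives goes back to Kato \cite{Ka}. The gain of half a derivative in the chain rule, and its proof by piecewise affine approximation, originate in \cite{BM}, \cite{Os}. Pineau and Taylor \cite{PT} extended this gain to complex powers and combined the two devices to prove local well-posedness in $H^s$ up to $s<\min\{p+5/2,2p+1\}$. Our Lemma \ref{L1} is a local inequality of this kind, which we prove by a Campanato type iteration. What is new here is the norm \eqref{norm} and the estimate \eqref{main} up to $\tau=0$.
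\vskip.1in

As an application we return to the IVP \eqref{NLS}. In dimensions $n\ge4$ the known small data theory does not even cover all the short range powers. Let
$$
p_*(n)=1+\frac{8}{\sqrt{n^2+4n+36}+n+2},\qquad p_*(4)=1.56\dots,\quad p_*(5)=3/2 .
$$

\begin{TB}$($\cite{GOV}, \cite{NO}$)$
Let $n\ge4$, $p_*(n)<p<1+4/n$ and $r=2/(p-1)-n/2$. If $u_0$ is small in $Z_{r,r}$, then the $L^2$ solution of the IVP \eqref{NLS} scatters in $L^2$.
\end{TB}

\underline{Remarks}: (a) The condition $p>p_*(n)$ is the condition $r<p$. The endpoint $p=p_*(n)$ is treated in \cite{NO}. See \cite{BFGV} for recent related work in fractional weighted spaces.

(b) For $\lambda>0$ and $1+2/n<p<1+4/n$, data in $Z_{1,1}$ of any size scatter in $L^2$ \cite{TY} and in $H^1$ \cite{BGTV}. These results use the sign of $\lambda$, and they do not give the point-wise decay.

(c) Cazenave and Naumkin \cite{CN1}, \cite{CN2} obtained scattering and modified scattering in all dimensions for data with a large quadratic phase which are bounded from below by a negative power of $\langle x\rangle$. Such solutions have no zeros, and no Schwartz datum is of this type. Non-vanishing data also appear in the recent work \cite{SW} on the final state problem.
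\vskip.1in

We shall prove the following two results, in which nothing is assumed about zeros or about the sign of $\lambda$.

\begin{theorem}\label{T2}
Let $n\in\{4,5\}$, $p\ge1+2/n$, $\lambda\in\R$ and $s>n/2$. There is $\epsilon_0>0$ such that if $\epsilon=\|u_0\|_{Z_{s,s}}\le\epsilon_0$, then the IVP \eqref{NLS} has a unique global solution, and
\begin{equation}\label{decay}
\|u(t)\|_\infty\le C\epsilon\,(1+|t|)^{-n/2},\qquad t\in\R.
\end{equation}
\end{theorem}

\begin{theorem}\label{T3}
Let $u$ be the solution given by Theorem \ref{T2}. There are $\delta>0$ and $W\in L^2\cap L^\infty$ such that, for $t\ge0$ and $y=x/(1+t)$,
$$
u(t,x)=(1+t)^{-n/2}e^{\frac{i|x|^2}{4(1+t)}}\Big(W(y)\,e^{-iS(t,y)}+\mathcal E(t,y)\Big),
$$
with $\|\mathcal E(t)\|_{L^2\cap L^\infty}\le C\epsilon(1+t)^{-\delta}$. Here
$$
S=\lambda|W|^{2/n}\log(1+t)\quad\text{if } p=1+2/n,\qquad S=0\quad\text{if }p>1+2/n.
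$$
In the second case $e^{-it\Delta}u(t)$ converges in $L^2$ as $t\to\infty$. The corresponding statements hold for $t\le0$.
\end{theorem}

\underline{Remarks}: (a) For $p=1+2/n$ these theorems extend Theorem A to $n=4,5$, with the same condition $s>n/2$. For $p>1+2/n$ they close the gap between $1+2/n$ and $p_*(n)$ in these dimensions.

(b) The rate in \eqref{decay} is attained unless $u_0=0$, since $\|W\|_2=\|u_0\|_2$.

(c) Theorem \ref{T2} is false for $s<n/2$. If $\lambda<0$, $p=1+2/n$ and $\mathcal Q$ is the ground state, the data of the standing waves $e^{i\omega^2t}\omega^n\mathcal Q(\omega x)$ tend to zero in $Z_{s,s}$ as $\omega\to0$.

(d) Our argument requires $n<3(1+2/n)+3/2$, as explained at the end of Section 2. We make no claim for $n\ge6$.
\vskip.1in

Section 2 contains the proof of Theorem \ref{T1}. Theorems \ref{T2} and \ref{T3} are deduced from it in Section 3.

\section{Proof of Theorem \ref{T1}}

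We fix the exponents
$$
q=1+\alpha,\quad \beta=s-\frac n2,\quad \sigma=\frac95,\quad \mu=s-\sigma,\quad \gamma=\sigma+2\mu,\quad \kappa=\frac{37}{20}.
$$
Since $n\in\{4,5\}$ and $0<\beta\le1/10$, they satisfy
\begin{equation}\label{exp}
0<\mu<1,\qquad 2<s<\gamma,\qquad \max\{\sigma,\gamma/2\}<\kappa<q+1/2\le2 .
\end{equation}
We call a function $G$ on the closed unit disc \emph{admissible} if it is $C^1$, is $C^3$ away from the origin, and satisfies $|\nabla^kG(z)|\le C|z|^{q-k}$ for $0\le k\le3$. By \eqref{V}, $F(z)=V(z)z$ is admissible. The constants hidden in $\lesssim$ depend only on $n,s,\nu,C_*$ and on the constant of admissibility.

We begin with a chain rule in one variable. Let $J$ be an interval of length $L$. We write $\delta_hg=g(\cdot+h)-g$ and $J_h=\{x\in J:x+3h\in J\}$. Let $\Lambda$ be a large integer, to be fixed below, and let $\mathcal D_j$ be the partition of $J$ into intervals of length $\ell_j=\Lambda^{-j}L$. For $I\in\mathcal D_j$ let $I^*$ be the union of $I$ and its right neighbor in $\mathcal D_j$, if there is one. Given $g:J\to\C$, let $\pi_I$ be the orthogonal projection of $g$ on the affine functions in $L^2(I)$, and put
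$$
E_j(g)^2=\sum_{I\in\mathcal D_j}\|g-\pi_I\|_{L^2(I^*)}^2 .
$$
For every affine $\pi$ one has $\|g-\pi_I\|_{L^2(I^*)}\lesssim\|g-\pi\|_{L^2(I^*)}$. Hence, by Poincar\'e's inequality, if $g=g_0+g_1$ and $g_1'=r_1+r_2$, then
\begin{equation}\label{Ej}
E_j(g)\lesssim\|g_0\|_{L^2(J)}+\ell_j\|r_1\|_{L^2(J)}+\ell_j^2\|r_2'\|_{L^2(J)}.
\end{equation}

\begin{lemma}\label{L1}
One can fix $\Lambda$ so that the following holds. If $G$ is admissible, $|g|\le m\le1/10$ and $0<3h\le L$, then
$$
\|\delta_h^3G(g)\|_{L^2(J_h)}\lesssim m^\alpha\sum_{\ell_j\ge3h}\Big(\frac h{\ell_j}\Big)^\kappa E_j(g)
+m^\alpha\Big(\frac hL\Big)^\kappa\inf_{z\in\C}\|g-z\|_{L^2(J)} .
$$
\end{lemma}

\begin{proof}
For an affine function $\pi$ and an interval $I$ with center $x_I$ set
$$
\Gamma(\pi,I)=b^3(a+b)^{q-3},\qquad a=|\pi(x_I)|,\quad b=|I|\,|\pi'|,
$$
with $\Gamma=0$ if $a=b=0$. Let $e_j^2=\sum_{I\in\mathcal D_j}|I|\,\Gamma(\pi_I,I)^2$. Notice that $|\pi_I|\le6m$ on $I^*$, and that $G$ has Lipschitz constant $O(m^\alpha)$ on the disc of radius $6m$.

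Let $k$ be the largest index with $\ell_k\ge3h$, and let $I\in\mathcal D_k$. For $x\in I\cap J_h$ we have $[x,x+3h]\subset I^*$ and
$$
|\delta_h^3G(\pi_I)(x)|\lesssim\Gamma(\pi_I,I).
$$
Indeed, if $a\ge3b$ then $|\pi_I|\ge a/2$ on $I^*$ and we use the bound on $\nabla^3G$. If $a\le3b$ we use $|G(\pi_I)|\lesssim b^q$. It follows that
\begin{equation}\label{fine}
\|\delta_h^3G(g)\|_{L^2(J_h)}\lesssim m^\alpha E_k(g)+e_k .
\end{equation}

Next, divide an interval $I$ into $\Lambda$ equal intervals $I'$. We claim that for affine $\pi$, with $C$ independent of $\Lambda$,
\begin{equation}\label{contr}
\sum_{I'}|I'|\,\Gamma(\pi,I')^2\le C\Lambda^{-2q-1}|I|\,\Gamma(\pi,I)^2 .
\end{equation}
We may assume $|I|=1$ and $b>0$. If $a\ge b$, then $|\pi|\ge a/2$ on $I$, so $\Gamma(\pi,I')\le C\Lambda^{-3}\Gamma(\pi,I)$, which suffices. If $a\le b$, then $\Gamma(\pi,I)\ge b^q/4$. Also $|\pi(x)|\ge b|x-x_0|$, where $x_0$ minimizes $|\pi|$ on $\R$. Since $6-2q>1$, the left side of \eqref{contr} is then at most
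$$
b^{2q}\Lambda^{-7}\sum_{I'}\big(|x_{I'}-x_0|+\Lambda^{-1}\big)^{2q-6}\le Cb^{2q}\Lambda^{-2q-1}.
$$
This proves \eqref{contr}.

The function $b^3(a+b)^{q-3}$ is homogeneous of degree $q$, and smooth on the closed quadrant minus the origin. Hence, for $I\in\mathcal D_j$ and $I'\in\mathcal D_{j+1}$ with $I'\subset I$,
$$
|I'|^{1/2}\,|\Gamma(\pi_{I'},I')-\Gamma(\pi_I,I')|\lesssim m^\alpha\|\pi_{I'}-\pi_I\|_{L^2(I')}\le m^\alpha\|g-\pi_I\|_{L^2(I')} .
$$
Together with \eqref{contr} this gives
$$
e_{j+1}\le C\Lambda^{-q-1/2}e_j+Cm^\alpha E_j(g)\le\Lambda^{-\kappa}e_j+Cm^\alpha E_j(g),
$$
once $\Lambda$ is fixed large enough, because $\kappa<q+1/2$. Finally, $\Gamma\le b^q$ gives
$$
e_0\lesssim m^\alpha L^{3/2}|\pi_J'|\lesssim m^\alpha\|g-z\|_{L^2(J)}\qquad\text{for every }z\in\C.
$$
We iterate and insert the result in \eqref{fine}, using $\ell_k\simeq h$.
\end{proof}

We now record some properties of the norms $\|\cdot\|_{[R]}$. They increase with $R$, they are comparable for comparable $R$, and convolution with an $L^1$ kernel is bounded on them. The operator $P_N$ has symbol supported in $N/2\le|\xi|\le2N$ for $N\ge2$, and in $|\xi|\le2$ for $N=1$. Bernstein's inequality reads
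\begin{equation}\label{bern}
\|P_Nf\|_\infty\lesssim N^{n/2}\|P_Nf\|_{[1/N]},\qquad\text{so that}\qquad \|P_Nf\|_\infty\lesssim N^{-\beta}\|f\|_{X_\tau}.
\end{equation}

Let $\psi\in C_0^\infty(\R^n)$, let $J\subset[0,T]$ be measurable, and let $0\le\tau\le T$ and $R\ge\rho_N(T)$. Then, with a constant depending on $\psi$,
\begin{equation}\label{lin}
\Big\|\int_Je^{i(\tau-\tau')\Delta}\psi(-i\nabla/N)f(\tau')\,d\tau'\Big\|_{[R]}\lesssim\sup_Q\int_J\|f(\tau')\|_{L^2(Q)}\,d\tau' ,
\end{equation}
where $Q$ has side $R$. To see this, tile $\R^n$ by such cubes. The operator under the integral is bounded on $L^2$, which takes care of the cubes within distance $CR$ of a given one. For $|y|\ge CR$, non-stationary phase bounds its kernel by $C_kN^n(N|y|)^{-k}$ for every $k$. Since $NR\ge1$, Young's inequality shows that a cube at distance $d\ge CR$ contributes with a factor $(d/R)^{-n-1}$, and these factors are summable.

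For a real number $M>0$ we write $P_{\le M}=\sum_{N\le M}P_N$ and $P_{>M}=1-P_{\le M}$. The next lemma estimates the nonlinearity at a fixed time.

\begin{lemma}\label{L2}
Let $0<T\le1$, $\|w\|_{X_T}\le A$ and $|w|\le m\le1/10$, and let $G$ be admissible. Then for all $N$ and all $R>0$,
\begin{align}
\|P_Nw\|_{[R]}&\lesssim A R^\mu N^{-\sigma},\label{env}\\
\|P_NG(w)\|_{[R]}&\lesssim m^\alpha A R^\mu N^{-\sigma}.\label{space}
\end{align}
\end{lemma}

\begin{proof}
If $R\ge1/N$, then \eqref{env} follows from \eqref{norm} and $\rho_N(T)\ge1/N$. In both inequalities the case $R<1/N$ follows from the case $R=1/N$ and \eqref{bern}, since $\mu<n/2$. So it remains to prove \eqref{space} for $R\ge1/N$.

For $N=1$ we use $|G(w)|\lesssim m^\alpha|w|$ and sum \eqref{env}. Let $N\ge2$ and $h=1/(4N)$. On the support of the symbol of $P_N$ the functions $e^{ih\xi_k}-1$, $1\le k\le n$, have no common zero. Hence $P_Nf=\sum_kK_k*\delta_{h,k}^3f$ with $\|K_k\|_1\lesssim1$, where $\delta_{h,k}$ is the increment in the variable $y_k$. It therefore suffices to bound $\|\delta_{h,k}^3G(w)\|_{[R]}$.

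We apply Lemma \ref{L1} on the segments in the direction $y_k$ of a cube of side $2R$, and take the $L^2$ norm in the other variables. In \eqref{Ej} we choose $g_1=P_{\le1/\ell_j}w$ and $r_1=0$. By \eqref{env} and $0<\sigma<2$, the norm of $E_j$ is at most
$$
C\|P_{>1/\ell_j}w\|_{[R]}+C\ell_j^2\|\nabla^2P_{\le1/\ell_j}w\|_{[R]}\lesssim AR^\mu\ell_j^\sigma .
$$
By \eqref{env}, \eqref{bern} and $\beta<1$, the norm of $\inf_z\|g-z\|_{L^2(J)}$ is at most
$$
C\|P_{>1/R}w\|_{[R]}+CR^{1+n/2}\|\nabla P_{\le1/R}w\|_\infty\lesssim AR^{\mu+\sigma}.
$$
Since $\sigma<\kappa$, Lemma \ref{L1} yields the bound $m^\alpha AR^\mu h^\sigma$.
\end{proof}

When $N^2T$ is large, \eqref{space} misses the bound required by \eqref{norm} by the factor $(N^2T)^\mu$. We recover this factor from the oscillation in time. From now on $v$ is as in Theorem \ref{T1}, and
$$
c(\tau)=\tau^{\nu-1},\qquad f(\tau)=c(\tau)F(v(\tau)).
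$$

\begin{lemma}\label{L3}
Let $J=[T_1,T]\subset[\tau_0,1]$ with $T_1\ge T/2$, and let $A=\sup_{\tau'\in J}\|v(\tau')\|_{X_T}$. Then for $0<\tau\le T$ the function
$$
\mathcal I=\int_Je^{i(\tau-\tau')\Delta}f(\tau')\,d\tau'\qquad\text{satisfies}\qquad\|\mathcal I\|_{X_T}\lesssim m^\alpha A .
$$
\end{lemma}

\begin{proof}
On $J$ we have $|c^{(k)}|\lesssim T^{-1-k}$. Fix $N$. In \eqref{norm} it is enough to consider $R\ge\rho_N(T)$, and we fix such an $R$.

If $N^2T\le1$, then $\rho_N(T)\le2/N$. By \eqref{lin} and \eqref{space}, $\|P_N\mathcal I\|_{[R]}\lesssim m^\alpha AR^\mu N^{-\sigma}$, which is the desired bound.

Assume from now on that $N^2T>1$, so that $N\ge2$ and $NT\le\rho_N(T)\le2NT$. With
$$
B=AR^\mu T^{-\mu},\qquad h=\frac1{4N^2},\qquad L=|J|,
$$
we have to show that
\begin{equation}\label{goal}
\|P_N\mathcal I\|_{[R]}\lesssim m^\alpha BN^{-\gamma}\simeq m^\alpha Bh^{\gamma/2}.
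\end{equation}
We shall use the following three bounds, which hold on $J$. Since $\mu<1$,
\begin{equation}\label{star}
AR^\mu M^{-\sigma}=BM^{-\gamma}(M^2T)^\mu\le BTM^{2-\gamma}\qquad\text{if }M^2T\ge1 .
\end{equation}
Next, for all dyadic $M$,
\begin{equation}\label{env2}
\|P_Mv\|_{[R]}\lesssim BM^{-\gamma}\max\{1,M/N\}^\mu .
\end{equation}
For $M^2T\le1$ this follows from \eqref{env}. For $M^2T\ge1$ it follows from \eqref{norm}, since $\rho_M(T)\ge MT$ and $R\ge NT$. Finally, we sum \eqref{env} over $M^2T\le1$ and \eqref{env2} over $M^2T>1$. As $\sigma<2<s=\gamma-\mu$, we get
\begin{equation}\label{lap}
\|\Delta v\|_{[R]}\lesssim BT^{\gamma/2-1}.
\end{equation}

\underline{Step 1: the phase of the group.} By \eqref{space} and \eqref{star},
\begin{equation}\label{bdry}
h\sup_J\|P_Nf\|_{[R]}\lesssim m^\alpha BN^{-\gamma}.
\end{equation}
If $L\le3h$, then \eqref{goal} follows from \eqref{bdry} and \eqref{lin}. Let $L>3h$, and let $\delta_h$ act on the time variable. With $\omega=|\xi|^2$, a change of variables gives
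\begin{equation}\label{parts}
\begin{aligned}
(e^{-ih\omega}-1)^3\int_Je^{i\tau'\omega}\widehat f\,d\tau'
&=\int_{J_h}e^{i\tau'\omega}\,\delta_h^3\widehat f\,d\tau'\\
&\quad+\sum_{k=0}^3(-1)^{3-k}\binom3ke^{-ikh\omega}\int_{J\setminus(J_h+kh)}e^{i\tau'\omega}\widehat f\,d\tau' .
\end{aligned}
\end{equation}
The sets $J\setminus(J_h+kh)$ have measure $3h$. On the support of the symbol of $P_N$ we have $1/16\le h\omega\le1$. There the functions $(e^{-ih\omega}-1)^{-3}e^{-ikh\omega}$ agree with $\psi_k(\xi/N)$ for fixed $\psi_k\in C_0^\infty$. By \eqref{lin} and \eqref{bdry}, the estimate \eqref{goal} is reduced to
\begin{equation}\label{goal2}
\sup_Q\int_{J_h}\|P_N\delta_h^3f\|_{L^2(Q)}\,d\tau'\lesssim m^\alpha Bh^{\gamma/2}.
\end{equation}

\underline{Step 2: the nonlinear phase.} For $\tau'\in J$ define
$$
v_T=v(T),\qquad\Theta(\tau',y)=V(v_T(y))\int_T^{\tau'}c,\qquad g=e^{i\Theta}v .
$$
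Then $|g|\le m$ and $g(T)=v_T$. Denoting time derivatives by a prime, \eqref{lens} gives
$$
g'=ie^{i\Theta}\Delta v-icH,\qquad H=F(g)-V(v_T)\,g .
$$
Since $H=F(g)-F(v_T)-V(v_T)(g-v_T)$, we have $|H|\lesssim|g-v_T|$ and $|H'|\lesssim|g'|$. By \eqref{lap} and Gronwall's inequality, on $J$,
\begin{equation}\label{g}
\|g-v_T\|_{[R]}+T\|g'\|_{[R]}\lesssim BT^{\gamma/2}.
\end{equation}
Put $\zeta=ce^{-i\Theta}$, so that $|\zeta^{(k)}|\lesssim T^{-1-k}$. By gauge invariance,
$$
f=\zeta F(g)=f_1+f_2,\qquad f_1=\zeta F(v_T),\qquad f_2=\zeta\,\big(F(g)-F(v_T)\big).
$$

We have $f_1'=T^{-2}G_{\tau'}(v_T)$, where
$$
G_{\tau'}(z)=T^2\big(c'-ic^2V(z)\big)\exp\Big(-iV(z)\int_T^{\tau'}c\Big)F(z).
$$
By \eqref{V} these functions are admissible, uniformly in $\tau'\in J$. So \eqref{space} and \eqref{star} bound the contribution of $f_1$ to \eqref{goal2} by
$$
CTh\sup_J\|P_Nf_1'\|_{[R]}\lesssim hT^{-1}m^\alpha AR^\mu N^{-\sigma}\lesssim m^\alpha Bh^{\gamma/2}.
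$$

In the contribution of $f_2$ we may discard $P_N$, by Minkowski's inequality. We use the point-wise identity
\begin{equation}\label{leibniz}
\delta_h^3f_2=\zeta\,\delta_h^3F(g)+\sum_{k=1}^3\binom3k\,(\delta_h^k\zeta)\;\delta_h^{3-k}\big(F(g)-F(v_T)\big)(\cdot+kh).
\end{equation}
Here $|\delta_h\zeta|\lesssim hT^{-2}$ and $|\delta_h^2\zeta|+|\delta_h^3\zeta|\lesssim h^2T^{-3}$. By \eqref{g}, the sum over $k$ contributes at most
$$
Cm^\alpha(h/T)^2\sup_J\big(T\|g'\|_{[R]}+\|g-v_T\|_{[R]}\big)\lesssim m^\alpha Bh^{\gamma/2},
$$
because $h\le T$ and $\gamma<4$. By the Cauchy--Schwarz inequality it remains to prove that, for every cube $Q$ of side $R$,
\begin{equation}\label{goal3}
T^{-1}L^{1/2}\|\delta_h^3F(g)\|_{L^2(J_h\times Q)}\lesssim m^\alpha Bh^{\gamma/2}.
\end{equation}

\underline{Step 3: the chain rule in time.} We apply Lemma \ref{L1} to $g(\cdot,y)$ for each $y\in Q$. Let $3h\le\ell_j\le L$ and $M=\ell_j^{-1/2}$, so that $T^{-1/2}\le M\le2N$. In \eqref{Ej} we take $g_0=e^{i\Theta}P_{>M}v$ and $g_1=e^{i\Theta}P_{\le M}v$. By \eqref{lens}, $g_1'=r_1+r_2$ with
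$$
r_1=ic\,e^{i\Theta}\big(P_{>M}F(v)-V(v_T)P_{>M}v\big),\qquad r_2=ie^{i\Theta}\Delta P_{\le M}v-icH .
$$
From \eqref{env2}, and from Lemma \ref{L2} and \eqref{star}, we obtain respectively
$$
\|g_0\|_{[R]}\lesssim BM^{-\gamma},\qquad\|r_1\|_{[R]}\lesssim T^{-1}AR^\mu M^{-\sigma}\le BM^{2-\gamma}.
$$
Using \eqref{lens} once more,
\begin{align*}
\|r_2'\|_{[R]}\lesssim{}&\|\Delta^2P_{\le M}v\|_{[R]}+T^{-1}\big(\|\Delta P_{\le M}v\|_{[R]}+\|\Delta P_{\le M}F(v)\|_{[R]}\big)\\
&+T^{-2}\big(\|g-v_T\|_{[R]}+T\|g'\|_{[R]}\big).
\end{align*}
The first term is $O(BM^{4-\gamma})$ by \eqref{env2} and $\gamma<4$. The second is $O(T^{-1}AR^\mu M^{2-\sigma})$ by Lemma \ref{L2}, hence $O(BM^{4-\gamma})$ by \eqref{star}. The third is $O(BT^{\gamma/2-2})$ by \eqref{g}, and $T^{\gamma/2-2}\le M^{4-\gamma}$. Thus \eqref{Ej} gives
$$
\|E_j(g)\|_{L^2(Q)}\lesssim L^{1/2}B\,\ell_j^{\gamma/2}.
$$
Also, by Poincar\'e's inequality and \eqref{g},
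$$
\Big\|\inf_z\|g-z\|_{L^2(J)}\Big\|_{L^2(Q)}\lesssim L^{3/2}BT^{\gamma/2-1}.
$$
By Lemma \ref{L1}, the left side of \eqref{goal3} is therefore at most
$$
Cm^\alpha B\Big(\frac LT\sum_{\ell_j\ge3h}h^\kappa\ell_j^{\gamma/2-\kappa}+h^\kappa L^{2-\kappa}T^{\gamma/2-2}\Big)\lesssim m^\alpha Bh^{\gamma/2},
$$
since $\gamma/2<\kappa<2$ and $h\le L\le T$. This proves the lemma.
\end{proof}

We can now finish the proof of Theorem \ref{T1}. Let $A_k$ be the supremum of $\|v(\tau)\|_{X_\tau}$ over $[2^{-k-1},2^{-k}]\cap[\tau_0,1]$. It is finite, since $v$ is continuous in $H^s$. In the Duhamel formula
$$
v(\tau)=e^{i(\tau-1)\Delta}v(1)+i\int_\tau^1e^{i(\tau-\tau')\Delta}f(\tau')\,d\tau'
$$
we split the integral at the points $2^{-j}$ and apply Lemma \ref{L3} to each piece. We use that $\|\cdot\|_{X_\tau}\le\|\cdot\|_{X_T}$ for $\tau\le T$, and that $\|\cdot\|_{X_T}\le2\|\cdot\|_{X_{\tau'}}$ for $T/2\le\tau'\le T$. The result is
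$$
A_k\le C\|v(1)\|_{H^s}+Cm^\alpha\sum_{j=0}^kA_j .
$$
If $Cm_0^\alpha\le1/2$ we can absorb $A_k$. Induction then gives
$$
A_k\le2C(1+2Cm^\alpha)^k\|v(1)\|_{H^s},
$$
which implies \eqref{main}.
\vskip.1in

\underline{Remark}: The dimension enters through three conditions. We need $\sigma<q+1/2$ for the chain rule in space, $\sigma+2\mu<2q+1$ for the chain rule in time, and $\sigma+\mu>n/2$ for \eqref{bern} to give H\"older continuity. Together they force $n<3q+3/2$, which holds for $n=5$ and fails for $n=6$.

\section{Proofs of Theorem \ref{T2} and Theorem \ref{T3}}

Decreasing $s$ if necessary, we assume that $n/2<s\le n/2+1/10$. Since $\overline{u(-t)}$ also solves the equation, it is enough to consider $t\ge0$.

\vskip3mm
\underline{Proof of Theorem \ref{T2}}:

We first check that, with $\phi(x)=|x|^2/4$,
\begin{equation}\label{data}
\|e^{i\phi}w\|_{H^s}\lesssim\|w\|_{Z_{s,s}} .
\end{equation}
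By density we may take $w$ in the Schwartz class. Let $\theta=s-2\in(0,1)$. For Schwartz functions one has (see \cite{St})
$$
D^\theta w(x)=c_\theta\int\frac{w(x+y)-w(x)}{|y|^{n+\theta}}\,dy .
$$
As in \cite{FLP}, this yields the point-wise formula
\begin{equation}\label{pointwise}
\begin{gathered}
D^\theta(e^{i\phi}w)=e^{i\phi}\big(D^\theta w+\Phi w\big),\\
\Phi w(x)=c_\theta\int\frac{e^{i(\phi(x+y)-\phi(x))}-1}{|y|^{n+\theta}}\,w(x+y)\,dy .
\end{gathered}
\end{equation}
The part of $\Phi$ where $|y|\ge1$ is bounded on $L^2$. For $|y|\le1$ the numerator is $O(\min\{1,|y|\langle x+y\rangle\})$. By Minkowski's inequality, the restriction of $w$ to $2^k\le\langle x\rangle<2^{k+1}$ contributes at most $C2^{k\theta}$ times its $L^2$ norm. These contributions have supports with bounded overlap. Hence
\begin{equation}\label{theta}
\|e^{i\phi}w\|_{H^\theta}\lesssim\|w\|_{H^\theta}+\|\langle x\rangle^\theta w\|_2 .
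\end{equation}
A derivative of order at most two of $e^{i\phi}w$ equals $e^{i\phi}$ times a linear combination of the functions $\partial^b(x^aw)$ with $|a|+|b|\le2$. Applying \eqref{theta} to them, we get
$$
\|e^{i\phi}w\|_{H^s}\lesssim\sum_{j=0}^2\big(\|\langle x\rangle^jw\|_{H^{s-j}}+\|\langle x\rangle^{s-j}w\|_{H^j}\big).
$$
Now \eqref{data} follows from the interpolation inequality (see \cite{NP})
$$
\|\langle x\rangle^{(1-\vartheta)s}w\|_{H^{\vartheta s}}\lesssim\|\langle x\rangle^sw\|_2^{1-\vartheta}\|w\|_{H^s}^{\vartheta},\qquad0\le\vartheta\le1 .
$$

Next we regularize \eqref{lens}. Notice that $\nu=n(p-1)/2-1\ge0$. For $0<\eta\le1$ let
$$
V_\eta(z)=\lambda\big((|z|^2+\eta^2)^{(p-1)/2}-\eta^{p-1}\big).
$$
These functions satisfy \eqref{V} with $C_*$ independent of $\eta$. Indeed, for $\eta\le|z|\le1$ we have $|\nabla^kV_\eta|\lesssim|z|^{p-1-k}$. For $|z|\le\eta$ we have $|V_\eta|\lesssim\eta^{p-3}|z|^2$ and $|\nabla^kV_\eta|\lesssim\eta^{p-1-k}$ for $k\ge1$. In both cases \eqref{V} follows from $p-1\ge\alpha$ and $\alpha<1$.

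By \eqref{data} we can choose $v_\eta(1)\in H^\infty$ converging to $e^{i\phi}\overline{u_0}$ in $H^s$ as $\eta\to0$, with $\|v_\eta(1)\|_{H^s}\lesssim\epsilon$. Since $V_\eta$ is smooth, the standard local theory gives a solution $v_\eta$ of \eqref{lens} with $V=V_\eta$ and values in $H^\infty$. By the Moser inequalities it can be continued towards $\tau=0$ as long as it remains bounded. Its $L^2$ norm is conserved.

We drop the index $\eta$ for the moment, and write $F(z)=V(z)z$ and $c=\tau^{\nu-1}$ as before. Fix $m\in(0,m_0]$ small, independently of $\eta$ and $\epsilon$, and suppose that $|v|\le m$ on $[\tau_0,1]$. Theorem \ref{T1} and \eqref{bern} bound the H\"older norm of $v$ of order $\beta$. The differentiated equation gives $|\frac d{d\tau}\|\nabla v\|_2|\lesssim m^\alpha\tau^{-1}\|\nabla v\|_2$. If $m$ is small enough, we conclude that on $[\tau_0,1]$
\begin{equation}\label{holder}
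\|v(\tau)\|_{C^\beta}+\|v(\tau)\|_{H^1}\lesssim\epsilon\,\tau^{-\beta/4}.
\end{equation}

We now reduce the equation to an ordinary differential equation, following the strategy of \cite{HN}. Let $Y=L^2\cap L^\infty$ and $w(\tau)=e^{\tau\Delta}v(\tau)$. Since $F$ is Lipschitz on the unit disc, $F(v)$ also satisfies \eqref{holder}. Therefore
\begin{equation}\label{heat}
\|w-v\|_Y+\tau\|\Delta w\|_Y+\|e^{\tau\Delta}F(v)-F(v)\|_Y\lesssim\epsilon\,\tau^{\beta/4}.
\end{equation}
By \eqref{lens}, $\partial_\tau w=(1+i)\Delta w-ic\,e^{\tau\Delta}F(v)$. Hence
\begin{equation}\label{ode}
\partial_\tau w=-ic\,V(w)\,w+\mathcal R,\qquad\|\mathcal R(\tau)\|_Y\lesssim\epsilon\,\tau^{\beta/4-1}.
\end{equation}
As $V$ is real, $|\partial_\tau|w||\le|\mathcal R|$. Integrating from $\tau=1$ and using \eqref{heat}, we find
\begin{equation}\label{bound}
\|v(\tau)\|_\infty\le C_0\epsilon\qquad\text{on }[\tau_0,1],
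\end{equation}
with $C_0$ independent of $\tau_0$ and $\eta$. Take $\epsilon_0$ so small that $C_0\epsilon_0\le m/2$ and $\|v(1)\|_\infty\le m/2$. A continuity argument then shows that $v_\eta$ exists on $(0,1]$ and satisfies \eqref{holder} and \eqref{bound} there.

On the unit disc the functions $V_\eta(z)z$ are uniformly Lipschitz, and $V_\eta(z)\to\lambda|z|^{p-1}$ uniformly. By Gronwall's inequality, $v_\eta$ converges in $C([\tau_0,1]:L^2)$ for every $\tau_0>0$. The limit $v$ solves \eqref{lens} with $V(z)=\lambda|z|^{p-1}$ and $v(1)=e^{i\phi}\overline{u_0}$, and it satisfies \eqref{holder} and \eqref{bound}. The function $u$ defined by \eqref{pc} is the desired solution, and \eqref{bound} is \eqref{decay}.

\vskip3mm
\underline{Proof of Theorem \ref{T3}}:

The limit $v$ satisfies \eqref{holder}, so \eqref{heat} and \eqref{ode} hold for it on $(0,1]$.

Let $p=1+2/n$, so that $c=1/\tau$. Since $|\partial_\tau|w||\le|\mathcal R|$, there is $\varrho\in Y$, $\varrho\ge0$, with
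$$
\||w(\tau)|-\varrho\|_Y\lesssim\epsilon\,\tau^{\beta/4}.
$$
Put $\widetilde w=e^{i\lambda\varrho^\alpha\log\tau}w$. By \eqref{ode},
$$
|\partial_\tau\widetilde w|\le|\mathcal R|+|\lambda|\,\tau^{-1}\big||w|^\alpha-\varrho^\alpha\big|\,|w|\lesssim|\mathcal R|+\tau^{-1}\big||w|-\varrho\big| .
$$
In the last step we used that $|(x^\alpha-\varrho^\alpha)x|\le|x^{1+\alpha}-\varrho^{1+\alpha}|+\varrho^\alpha|x-\varrho|$ for $x\ge0$. Thus $\widetilde w$ converges in $Y$ as $\tau\to0$, at the rate $\epsilon\tau^{\beta/4}$. We denote the limit by $\overline W$. Then $|W|=\varrho$, and by \eqref{heat}
$$
\big\|\overline{v(\tau)}-We^{i\lambda|W|^\alpha\log\tau}\big\|_Y\lesssim\epsilon\,\tau^{\beta/4}.
$$
Since $\log\tau=-\log(1+t)$, this is the claim with $\delta=\beta/4$.

Let $p>1+2/n$, so that $\nu>0$. Then \eqref{ode} gives $\|\partial_\tau w\|_Y\lesssim\epsilon\,\tau^{\delta-1}$ with $\delta=\min\{\nu,\beta/4\}$. Hence $w$, and with it $v$, converges in $Y$ to a function $\overline W$ at the rate $\epsilon\tau^\delta$. Finally, by \eqref{decay} and the conservation of the $L^2$ norm,
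$$
\big\|\partial_t\big(e^{-it\Delta}u(t)\big)\big\|_2\le|\lambda|\,\|u(t)\|_\infty^{p-1}\|u_0\|_2\lesssim\epsilon^p(1+t)^{-1-\nu}.
$$
The right side is integrable, so $e^{-it\Delta}u(t)$ converges in $L^2$. This completes the proof.

\end{document}
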